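\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newcommand{\oG}{\overline{G}}
\newcommand{\ba}{\mathbb A}
\newcommand{\bc}{\mathbb C}
\newcommand{\sco}{\mathcal O}
\newcommand{\scx}{\mathcal X}
\newcommand{\scz}{\mathcal Z}
\newcommand{\bfs}{\mathbf s}
\newcommand{\bfk}{\mathbf k}
\newcommand{\sfw}{\mathsf w}
\newcommand{\al}{\alpha}
\newcommand{\lam}{\lambda}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sat}{Sat}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

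\begin{document}

\title{The Shimura correspondence for Brylinski-Deligne extensions of unitary and other classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a unitary, special orthogonal or symplectic group, not necessarily quasi-split, over a number field containing the $2n$-th roots of unity. We prove that every genuine cuspidal representation of the standard $n$-fold cover of $G$ has a functorial lift to a general linear group. For unitary groups we also determine the multiplicities in the generic part of the spectrum, and we construct the local Langlands correspondence for discrete series in every residual characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Langlands program for covering groups predicts that the Hecke eigenvalues of a genuine cusp form also occur on a linear group. Shimura's lift of forms of half-integral weight is the first instance. In this paper we prove the prediction for covers of arbitrary degree of unitary, orthogonal and symplectic groups, split or not. For unitary groups we go on to describe the generic spectrum and the local discrete series.

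\subsection{The lifting problem}

Cai \cite{Cai} developed the twisted doubling integrals for Brylinski-Deligne (BD) extensions \cite{BD} of classical groups, allowing non-split forms. These integrals are expected to represent tensor product $L$-functions for $\oG\times\GL_k$. For linear groups, such integrals and the converse theorem yield functorial lifts \cite{CFK}, and the analogous lift for covers is a principal aim of the theory \cite{Kap}. For covers, however, the integrals require Speh type representations whose existence is conjectural in \cite{Cai,Kap}.

We recall the known cases of the lift. Flicker \cite{Fl80} treated covers of $\GL_2$. Flicker and Kazhdan \cite{FK86,FK88} treated covers of $\GL_m$ for representations with a supercuspidal component, and Mezo \cite{Mez} did so under a coprimality condition on the degree. The double cover of $\Sp_{2m}$ is understood through the theta correspondence \cite{GS,GI} and through Li's theory of endoscopy \cite{Li11,Li21}. In higher degree, Li \cite{Li20} defined stable conjugacy for covers of $\Sp_{2m}$, extending unpublished work of Hiraga and Ikeda on $\SL_2$. Some tame supercuspidal packets are constructed in \cite{Li20,LZ}.

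\subsection{Main results}

Let $n\geq2$, and let $F$ be a number field containing $\mu_{2n}$. For odd $n$ this is just the condition $\mu_n\subset F$. Let $E$ be $F$ or a quadratic extension, and let $G$ be the connected isometry group of a symplectic, quadratic or hermitian space $V$ over $E$. The \emph{standard cover} $\oG$ is the pullback of Matsumoto's $n$-fold cover of $\SL_F(V)$. It is a BD cover with $Q(\sum y_ie_i^\vee)=\sum y_i^2$. Define $N$ by the following table.
\[
\begin{array}{c|c|c|c|c}
G&\U_m&\SO_{2m}&\Sp_{2m}&\SO_{2m+1}\\ \hline
N&m&2m&2m+1\ (n\text{ odd}),\ \ 2m\ (n\text{ even})&2m\ (4\nmid n),\ \ 2m+1\ (4\mid n)
\end{array}
\]
A genuine unramified representation has a Satake parameter in $\GL_N(\bc)$; see Section \ref{sec:unr}.

\begin{Thm}\label{thm:A}
Let $\pi$ be a genuine cuspidal representation of $\oG(\ba)$. There is an isobaric automorphic representation $\Pi$ of $\GL_N(\ba_E)$ with the same Satake parameters as $\pi$ at almost all places.
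\end{Thm}

We call $\Pi$ the \emph{lift} of $\pi$. No genericity or local condition is imposed on $\pi$, and $V$ is arbitrary.

Now let $G$ be unitary. Put $\varsigma=1$ if $4\mid n$, and $\varsigma=(-1)^{m-1}$ otherwise. Let $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_t$ be a representation of $\GL_m(\ba_E)$, where the $\Pi_i$ are distinct, cuspidal, and conjugate self-dual of sign $\varsigma$. Each $I\subset\{1,\dots,t\}$ defines a parameter of a linear group $\U_a\times\U_b$. Transferring its stable character at $v$ gives an explicit distribution $X_{\Pi_v,I}$ on $\oG_v$; see Section \ref{sec:unitary}.

\begin{Thm}\label{thm:B}
For every sufficiently large finite set $S$ of places and all test functions $f_v$,
\[
\sum_\pi m_{\rm cusp}(\pi)\prod_{v\in S}\tr\pi_v(f_v)=2^{-t}\sum_I\prod_{v\in S}X_{\Pi_v,I}(f_v).
\]
Here $\pi$ runs over the genuine cuspidal representations with lift $\Pi$ that are spherical outside $S$.
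\end{Thm}

By linear independence of characters, this determines the multiplicity of every $\pi$ with lift $\Pi$.

For the local statement let $E/F$ be a quadratic extension of $p$-adic fields with $\mu_{2n}\subset F$. We allow $p\mid n$. A \emph{discrete parameter} is an $m$-dimensional sum $\phi=\phi_1\oplus\dots\oplus\phi_t$ of distinct irreducible conjugate self-dual representations of $W_E\times\SL_2(\bc)$ of sign $\varsigma$.

\begin{Thm}\label{thm:C}
The genuine discrete series of the covers attached to the two hermitian spaces of dimension $m$ are partitioned into packets $\mathcal P_\phi$, indexed by the discrete parameters. The packet $\mathcal P_\phi$ has $2^t$ members, and their characters span the same space as the distributions $X_{\phi,I}$.

If $\pi$ is as in Theorem \ref{thm:B}, and $\Pi_v$ has discrete parameter $\phi$ at a non-split place $v$, then $\pi_v\in\mathcal P_\phi$.
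\end{Thm}

We do not treat groups over non-commutative division algebras, or twists of $\oG$ by BD extensions with $Q=0$. We also do not label the members of $\mathcal P_\phi$ by characters of a component group. For linear groups we use the classification of Arthur \cite{Art13} and Mok \cite{Mok}, whose remaining inputs are supplied in \cite{AGIKMS,HD}.

\subsection{The method}

We compare traces, and so avoid the Speh type representations. There are two main ingredients.

The first is a uniform transfer factor. A regular element of a classical group is a product of two involutions of $V$, an observation going back to Wonenburger \cite{Won}. This writes it as a commutator in $\GL_F(V)$, and a commutator has a canonical lift. The product formula for the transfer factor is then automatic, and the sign in the fundamental lemma can be read off from one lattice. The description of good elements and the need for a calibrating sign are known for $\Sp_{2m}$ from \cite{Li20}. The reduction to Lie algebras follows the pattern of \cite{Li11}.

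The second is a way of removing the continuous spectrum without the full trace formula, and without a fundamental lemma for the whole Hecke algebra. We use Iwahori operators like those of Flicker \cite{Fl88} and Labesse \cite{Lab}. As in \cite{FK88}, the product formula forces the rational elements in their support to be elliptic. As in \cite{LV,BLZZ}, multipliers isolate a cuspidal representation. We keep the level under control by always selecting the Langlands exponent of the local representation.

\subsection{Structure of this paper}

Sections \ref{sec:covers} and \ref{sec:unr} contain preliminaries. Section \ref{sec:transfer} defines the transfer and states its properties; two longer proofs are postponed to Section \ref{sec:descent}. The global identity is proved in Section \ref{sec:global}. We deduce Theorem \ref{thm:A} in Section \ref{sec:lift}, and Theorems \ref{thm:B} and \ref{thm:C} in Section \ref{sec:unitary}. Section \ref{sec:L} concerns $L$-functions.

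\subsection{Notation}

\begin{itemize}
\item We put $r=n/\gcd(2,n)$ and fix $\mu_n\hookrightarrow\bc^\times$. Note that $-1$ is an $n$-th power in $F$, and that all archimedean places are complex.
\item $(\ ,\ )_L$ and $(\ ,\ )_{L,2}$ are the Hilbert symbols of orders $n$ and $2$ of an \'etale algebra $L$.
\item If $n\equiv2\bmod4$, then $\sfw$ is the Weil factor of a fixed additive character, so that $\sfw(xy)=\sfw(x)\sfw(y)(x,y)_2$. Otherwise $\sfw=1$.
\item Test functions are anti-genuine, compactly supported, and $K$-finite at complex places. We regard them as measures. The orbital integral $O(\tilde\delta,f)$ includes the factor $|D(\delta)|^{1/2}$, and depends only on a measure on the centralizer. Tori carry Tamagawa measures globally.
\item An element is \emph{good} if its centralizer commutes with its lifts. Orbital integrals vanish at the other elements.
\end{itemize}

\section{Classical groups and their covers}\label{sec:covers}

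\subsection{The groups}

Let $F$ be local or global. We consider spaces $(V,h)$ of four types:
\begin{itemize}
\item[(C)] symplectic of dimension $2m$;
\item[(D)] quadratic of dimension $2m$;
\item[(B)] quadratic of dimension $2m+1$, scaled so that $\det h\in2F^{\times2}$;
\item[(U)] hermitian of rank $m$ over an \'etale quadratic algebra $E=F[\sqrt d]$.
\end{itemize}
Type (U) with $E=F\times F$ and $d=1$ gives $\GL_m$. We allow this case globally too, since it occurs in Levi subgroups. We then work modulo the central subgroup $\mathbb R_{>0}$. The split group $\SO_2$ is counted as $\GL_1$.

For even orthogonal groups we work throughout modulo the outer automorphism. In particular, test functions and multipliers are taken to be invariant under it.

\subsection{The covers}

The cover of $\SL_F(V)$ extends to the Kazhdan-Patterson cover of $\GL_F(V)$. We use the following facts from \cite[Chapter 0]{KP}.
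\begin{itemize}
\item[(K1)] Let $F$ be local, and let $x\in\SL_F(V)$ lie in an \'etale subalgebra $A$ of $\mathrm{End}_F(V)$. Then $y\tilde xy^{-1}=(x,\det_Ay)_A\,\tilde x$ for $y\in\GL_A(V)$.
\item[(K2)] In large residual characteristic, the cover splits over the stabilizer $\GL(\Lambda)$ of a lattice. The restriction $\bfk_\Lambda$ of the splitting to $\SL(\Lambda)$ is unique.
\item[(K3)] The adelic cover splits over the rational points.
\end{itemize}
The formula in (K1) is usually stated for maximal $A$. The general case follows, because both sides define characters of $\GL_A(V)$.

By (K1), the factors of a Levi subgroup $\prod\GL_{m_i}(E)\times G'$ commute in $\oG$. Each factor carries its standard cover, by compatibility with Weil restriction \cite[\S2]{Li20}.

In type (U) the double cover has a genuine automorphic character \cite{GR}. If $n\equiv2\bmod4$, twisting by it identifies genuine representations in degrees $n$ and $n/2$. We fix such a character and use it to define parameters. For $\GL_m$ we choose it to be $\sfw$ on each diagonal coordinate, with respect to the lifts below. \emph{Thus in type (U) we assume from now on that $n$ is odd or $4\mid n$.} For odd $n$ we fix a unitary character $\mu$ of $E^\times$, or of $\ba_E^\times/E^\times$, extending the quadratic character of $E/F$.

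\subsection{Lifting by involutions}

Let $L$ be an \'etale $E$-algebra with an involution extending that of $E$, of rank two over its fixed algebra $L_0$. We write $L^1$ for the group of elements of norm one, and $\eta$ for the quadratic character of $L/L_0$. Over each field factor of $L_0$, the algebra $L$ is either a field or \emph{split}.

Call $\delta\in G$ \emph{regular} if its characteristic polynomial over $E$ is separable. Let $P$ be that polynomial, with the factor $x-1$ removed in type (B), and put $L=E[x]/(P)$. Then $V=L\xi$ for some vector $\xi$, apart from a fixed line in type (B) on which we let $L^\times$ act trivially. The centralizer of $\delta$ is $L^1$, and
\[
h(x\xi,y\xi)=\tr_{L/E}(c_\xi x\bar y)\qquad\text{for some }c_\xi\in L^\times .
\]
The conjugacy classes with a given $P$ correspond to those classes of $c_\xi$ modulo norms for which the resulting space is isometric to $V$. In type (B) the form on the line is determined by $\det h$.

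Let $\tau_\xi\in\GL_F(V)$ be the involution $x\xi\mapsto\bar x\xi$, acting trivially on the line. For any $\delta=\omega/\bar\omega\in L^1$ we have $\delta=[\omega,\tau_\xi]$. Define $\bfs_\xi(\delta)\in\oG$ to be the commutator of lifts of $\omega$ and $\tau_\xi$.

\begin{Lem}\label{lem:s}
The element $\bfs_\xi(\delta)$ does not depend on $\omega$. It has the following properties.
\begin{enumerate}
\item $\bfs_{y\xi}(\delta)=(\delta,y)_L\,\bfs_\xi(\delta)$ and $\bfs_\xi(\delta\delta')=(\delta',\omega)_L\,\bfs_\xi(\delta')\bfs_\xi(\delta)$.
\item In large residual characteristic, $\bfs_\xi(\delta)=\bfk_\Lambda(\delta)$ for every lattice $\Lambda$ stable under $\delta$ and $\tau_\xi$.
\item For global $\delta$ and $\xi$, the product of the local lifts is the rational lift of $\delta$.
\end{enumerate}
\end{Lem}

\begin{proof}
Write $\tau=\tau_\xi$. Since $-1$ is an $n$-th power, $\tau$ is an $n$-th power in $F[\tau]$. Hence every element commuting with $\tau$ commutes with its lifts. It follows that the commutator of lifts of $g$ and $\tau$ depends only on $g\tau g^{-1}$. For $g=\omega$ this element is $\delta\tau$, which proves the first assertion.

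Part (1) follows from (K1), using $\tau_{y\xi}=y\tau y^{-1}$ and $[\omega\omega',\tau]=\omega[\omega',\tau]\omega^{-1}[\omega,\tau]$. In (2), the involutions $\tau$ and $\delta\tau$ of $\Lambda$ have eigenspaces of the same ranks. They are therefore conjugate by some $g\in\GL(\Lambda)$, and we may compute the commutator with $g$ and use (K2). Part (3) follows from (K3).
\end{proof}

\section{Unramified representations}\label{sec:unr}

Call a finite place \emph{unramified} if $p$ is large in terms of $m$ and $n$, the field is unramified over $\mathbb Q_p$, the space $V$ has a self-dual lattice, $d$ is a unit, and the auxiliary characters are unramified. In this section $F$ is the completion at such a place. We lift the stabilizer $K$ of a self-dual lattice $\Lambda$ by $\bfk_\Lambda$.

\subsection{Satake parameters}

A maximally split torus is $T=L^1$, where $L=L_{\rm an}\times(E'\times E')^k$. Here $E'=E$ if $E$ is a field and $E'=F$ otherwise, and $L_{\rm an}$ is zero or the unramified quadratic extension of $F$. We choose $T$ and $\xi$ so that $\Lambda\cap L\xi=\sco_L\xi$ and $c_\xi=(1,\pm1)$ on each split factor.

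Write elements of $T$ as $(x_{\rm an},x_1,\dots,x_k)$. By (K1), the center of $\overline T$ lies over the elements whose coordinates $x_1,\dots,x_k$ are $r$-th powers. By Lemma \ref{lem:s}, its genuine unramified characters are
\[
\chi_\al\bigl(\bfs_\xi(x_{\rm an},x_1^r,\dots,x_k^r)\bigr)=\prod_i\sfw(x_i)\,\al_i^{\val x_i},\qquad\al\in(\bc^\times)^k .
\]
We write $\chi_1$ for the character with all $\al_i=1$. Let $I(\al)$ be the corresponding principal series.

The \emph{Satake parameter} $\Sat(\al)\in\GL_N(\bc)$ of a constituent of $I(\al)$ has eigenvalues $\al_i^{\pm1}$, together with $1$ if $N=2k+1$, and with $1,-1$ if $N=2k+2$. The exception is type (U) with $E$ split. There the eigenvalues are the $\al_i$ at the first place of $E$ and their inverses at the second.

\subsection{Iwahori operators}

Let $\mathcal C$ be the semigroup of $\lam\in\mathbb Z^k$ with $\lam_1>\dots>\lam_k>0$. For $\GL_m$ omit the last inequality. Put $t_\lam=\bfs_\xi(1,\varpi^{r\lam_1},\dots,\varpi^{r\lam_k})$. Let $B$ be the Borel subgroup whose radical is contracted by these elements, and let $\mathcal I\subset K$ be the corresponding Iwahori subgroup, with idempotent $e_{\mathcal I}$. Define
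\[
\theta_\lam=\chi_1(t_\lam)^{-1}\delta_B(t_\lam)^{-1/2}\,e_{\mathcal I}*t_\lam*e_{\mathcal I}.
\]
The Iwahori factorization and Jacquet's lemma give the following properties.
\begin{itemize}
\item We have $\theta_\lam*\theta_{\lam'}=\theta_{\lam+\lam'}$.
\item The support of $\theta_\lam$ consists of the $\mathcal I$-conjugates of $\mu_nt_\lam(T\cap K)$. On the good elements of this set, $O(\cdot,\theta_\lam)=\chi_1^{-1}/\vol(T\cap K)$.
\item The non-zero joint eigenvalues of the $\theta_\lam$ on $\pi^{\mathcal I}$ are the characters $\lam\mapsto\al^\lam$ such that $\chi_\al$ occurs in the normalized Jacquet module of $\pi$.
\end{itemize}
We call such an $\al$ an \emph{exponent} of $\pi$, and write $m_\al(\pi)$ for the dimension of its generalized eigenspace. The same definitions apply to linear groups, with $n=1$. For a split even orthogonal group we add to $\theta_\lam$ its outer conjugate. The two summands can be treated separately in all that follows.

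We say that $\al$ is \emph{leading} if $|\al_1|\geq\dots\geq|\al_k|\geq1$, again omitting the last inequality for $\GL_m$.

\begin{Lem}\label{lem:leading}
An irreducible genuine spherical representation has a leading exponent. An irreducible representation of a linear unramified group that has a leading exponent is spherical for some hyperspecial subgroup.
\end{Lem}

\begin{proof}
A spherical $\pi$ embeds in some $I(\al)$. If $\al$ is not leading, the intertwining integral for some simple reflection converges and moves $\al$ towards the leading chamber. It is non-zero on the spherical vector, by the Gindikin-Karpelevich formula \cite{McN}. So it is injective on $\pi$, and we can repeat the step.

In the linear case, a representation with leading exponent $\al$ embeds in $I(\al)$. It is therefore the Langlands subrepresentation attached to a summand of a unitary unramified principal series of a Levi subgroup. Thus it lies in an unramified $L$-packet, and every member of such a packet is spherical for some hyperspecial subgroup \cite{Keys,Mis}.
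\end{proof}

\section{Transfer}\label{sec:transfer}

\subsection{Roots of good elements}

\begin{Def}
A \emph{root} of $\delta\in L^1$ is a pair $(\ve,\gamma)\in L_0\times L^1$ with $\ve^2=1$ and $\delta=\ve^{n-1}\gamma^r$. We write $L=L^+\times L^-$ according to the sign of $\ve$. The \emph{character} of the root is the character of $L_0^\times$ given by
\[
\chi=\begin{cases}(\omega\bar\omega,\cdot)_{L_0,2},\ \text{ where }\gamma=\omega/\bar\omega,&n\text{ even},\\
1\text{ on }L_0^+\text{ and }\eta\text{ on }L_0^-,&n\text{ odd}.\end{cases}
\]
Over a number field it is an id\`ele class character.
\end{Def}

\begin{Lem}\label{lem:roots}
\begin{enumerate}
\item We have $\chi(y\bar y)=(\delta,y)_L$.
\item An element $\delta$ has a root if and only if $(\delta,\cdot)_L$ is trivial on $L^1$. Over a number field the condition is imposed at every place. For regular $\delta$ it says that $\delta$ is good.
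\item If a root exists, then on a non-split factor of $L$ there are exactly two, and their characters differ by $\eta$. On a split factor, $\gamma$ is determined up to $\mu_{2r}$.
\end{enumerate}
\end{Lem}

\begin{proof}
For odd $n$, both sides of (1) equal $1$. For even $n$ we have $(\delta,y)_L=(\gamma,y)_{L,2}=(\omega\bar\omega,y)_{L,2}=\chi(y\bar y)$.

Since $(\delta,y/\bar y)_L=(\delta,y)_L^2$, the condition in (2) says that $\delta$ is locally an $r$-th power. By Kummer theory it is then globally an $r$-th power, say $\delta=u^r$. Now $u\bar u\in\mu_r$ is the square of some $\zeta\in\mu_{2r}(L_0)$. So $u/\zeta\in L^1$ and $\delta=\pm(u/\zeta)^r$ on each factor. This gives a root. The converse follows from (1).

Two choices of $\gamma$ differ by $\mu_{2r}$, which meets $L^1$ in $\pm1$ on a non-split factor. So the two roots there are $(\pm1,\gamma)$ for odd $n$. For even $n$ they are $(\ve,\gamma)$ and $((-1)^r\ve,-\gamma)$, and passing from one to the other multiplies $\omega\bar\omega$ by the discriminant of $L/L_0$.
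\end{proof}

\subsection{The linear groups}

We attach to $\oG$ the following quasi-split groups $H$, for all ordered pairs $(a,b)$ with $a+b=m$.
\[
\begin{array}{c|c|c|c}
&n\text{ odd}&n\equiv2\bmod4&4\mid n\\ \hline
\text{(U)}&\U_a\times\U_b&&\U_a\times\U_b\\
\text{(D)}&\SO_{2a}\times\SO_{2b}&\SO_{2a}\times\SO_{2b}&\SO_{2a}\times\SO_{2b}\\
\text{(C)}&\Sp_{2a}\times\SO_{2b}&\SO_{2a+1}\times\SO_{2b+1}&\SO_{2a+1}\times\SO_{2b+1}\\
\text{(B)}&\SO_{2a+1}\times\SO_{2b+1}&\SO_{2a+1}\times\SO_{2b+1}&\Sp_{2a}\times\SO_{2b}
\end{array}
\]
The even orthogonal factors have arbitrary discriminants, except that in type (D) their product is the discriminant of $V$.

A regular stable class in $H$ gives an algebra $L=L^+\times L^-$, a sign $\ve=(1,-1)$, and an element $\gamma\in L^1$. In type (B) with $n\equiv2\bmod4$ we change the sign of $\gamma$ on $L^-$. We denote the class by $\gamma$ and put $\delta=\ve^{n-1}\gamma^r$. We consider only those classes for which $\delta$ is regular.

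\subsection{The transfer factor}

Suppose that $\delta$ is realized in $G$, with generator $\xi$. In type (U) with $n$ odd, put
\[
\Delta(\gamma,\xi)=\mu\bigl(N_{L^-/E}(c_\xi P'(\delta))\bigr).
\]
In all other cases put $\Delta(\gamma,\xi)=\chi(c)$, where $c=c_\xi P'(\delta)/\varrho$ and $\varrho$ is given by
\[
\text{(C)}\ \delta^{m-1},\quad
\text{(D)}\ \delta^{m-1}(\delta-\delta^{-1}),\quad
\text{(B)}\ \frac{\delta^{m-1}(\delta+1)}{(\delta-1)P(-1)},\quad
\text{(U)}\ \sqrt d^{\,m-1}e^{m-2}N_{L/E}(e).
\]
Here $e=\gamma^{r/2}\sqrt d^{\,(1-\ve)/2}$, so that $e/\bar e=\delta$. In each case $c\in L_0^\times$. In type (U) this follows from
\begin{equation}\label{eq:Pprime}
P'(\delta)/\overline{P'(\delta)}=(-1)^{m-1}\delta^{m-2}N_{L/E}(\delta).
\end{equation}
In every case, multiplying $c_\xi$ by $y\in L_0^\times$ multiplies $\Delta$ by $\chi(y)$.

If $n\equiv2\bmod4$, let $\sfw(\gamma)$ be the value of $\sfw$ at the product of the spinor norms of the two components of the given element of $H$. Otherwise let $\sfw(\gamma)=1$. For a test function $f$ over a local field, define
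\begin{equation}\label{eq:transfer}
f^H(\gamma)=\sfw(\gamma)\sum\Delta(\gamma,\xi)\,O(\bfs_\xi(\delta),f).
\end{equation}
The sum is over the conjugacy classes in $G$ with polynomial $P$. By Lemmas \ref{lem:s}(1) and \ref{lem:roots}(1), each term is independent of $\xi$. The next two theorems are proved in Section \ref{sec:descent}.

\begin{Thm}\label{thm:transfer}
At a finite place, $f^H$ is the stable orbital integral of a test function on $H$.
\end{Thm}

\begin{Thm}\label{thm:FL}
At an unramified place, the transfer of the unit of the spherical Hecke algebra is the unit if $H$ is unramified, and is zero otherwise.
\end{Thm}

\subsection{Iwahori operators and complex places}

Define unitary characters $\nu^\pm$ of $E^\times$, or Hecke characters in the global case, as follows.
\begin{itemize}
\item In type (U) with $n$ odd, $\nu^+=\mu^{nb}$ and $\nu^-=\mu^{n(m+b-2)}$.
\item In type (U) with $4\mid n$, $\nu^+=\mu_0^{a-1}$ and $\nu^-=\mu_0^{b-1}$, where $\mu_0=(\cdot,\sqrt d)_{E,2}$.
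\item In types (C) and (D) with $n$ odd, both are the discriminant character of $\SO_{2b}$.
\item In the remaining cases both are trivial.
\end{itemize}
For $\gamma=(x_{\rm an},x_1,\dots,x_k)$ put $\nu(\gamma)=\prod_i\nu^{\ve_i}(x_i)$.

\begin{Lem}\label{lem:theta}
At an unramified place, the transfer of $\theta_\lam$ is zero unless $H$ has a maximally split torus with the same algebra $L$ as $T$. In that case it is
\[
\sum_w\nu(\varpi^{w\lam})\,\theta_{w\lam},
\]
where $w$ runs over the ways of distributing the entries of $\lam$, in order, between the two factors of $H$.
\end{Lem}

\begin{proof}
By the description of the support of $\theta_\lam$, only elements $\gamma$ with valuations $w\lam$ contribute, each through a single class in $G$. With $\xi$ as in Section \ref{sec:unr}, we must show that
\[
\sfw(\gamma)\Delta(\gamma,\xi)=\nu(\gamma)\prod_i\sfw(x_i).
\]
The entries of $\lam$ are distinct. Hence each difference of eigenvalues of $\delta$ that involves a split factor equals the larger eigenvalue, up to sign and a principal unit.

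Let $E=F$ and let $n$ be even. Then $(x,x)_2=1$ for all $x$. A pair $i<j$ contributes $(x_ix_j,x_i^r)_2=(x_i,x_j)_2^r$ to $\Delta$. The factor $L_{\rm an}$ pairs with $x_j$ in the same way, through the spinor norm of $x_{\rm an}$, which has even valuation. The other terms, including $P(-1)$ in type (B), give symbols $(x,x)_2$ or symbols of units. If $4\mid n$ the product is $1$. If $n\equiv2\bmod4$ it is $\sfw(\gamma)^{-1}\prod\sfw(x_i)$.

Let $E=F$ and let $n$ be odd. Then $\Delta=1$ unless $L_{\rm an}\neq0$ lies in $L^-$, and in that case $\Delta=\eta(\prod x_i)$. This is $\nu(\gamma)$.

Consider type (U) with $n$ odd. A split factor of $L^-$ contributes the value of $\mu$ at the first coordinate of \eqref{eq:Pprime}. If $L_{\rm an}\neq0$ lies in $L^-$, then $b$ is odd and $L_{\rm an}$ contributes $\prod\mu(x_i^n)$. The product is $\nu(\gamma)$.

Finally consider type (U) with $4\mid n$. Modulo squares, the $i$-th coordinate of $c$ is $(x_i^{m-2}N_{L/E}\gamma)^{r/2}$ times $\sqrt d^{\,a-1}$ or $\sqrt d^{\,b-1}$, according to $\ve_i$. The first factor contributes nothing. Indeed $N_{L/E}\gamma$ has first coordinate $\prod x_i$ at a split place, and it is a square at an inert place. On $L_{\rm an}$ the character $\chi$ is unramified and $c$ has even valuation. So again $\Delta=\nu(\gamma)$.
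\end{proof}

At a complex place the cover splits, and $f^H(\gamma)$ is a constant multiple of $\nu(\gamma)O(\delta,f)$. Its Fourier transform at a character $\omega'$ of the torus vanishes unless $\omega'\nu=\omega^r$ for some character $\omega$. In that case it is a constant times $\omega(\ve^{n-1})$ times the trace of $f$ on the principal series of $\omega$. By the trace Paley-Wiener theorem \cite{CD}, $f^H$ comes from a test function.

The same formula shows that transfer commutes with Arthur's multipliers \cite{Art83}. Recall that a multiplier $\beta$ is a Weyl-invariant compactly supported distribution on a real form $\mathfrak h$ of a Cartan subalgebra. It gives a test function $f_\beta$ with $\pi(f_\beta)=\hat\beta(\ell)\pi(f)$, where $\ell$ is the infinitesimal character of $\pi$. The support of $f_\beta$ exceeds that of $f$ by at most the radius of the support of $\beta$.

\section{The main global identity}\label{sec:global}

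Now let $F$ be a number field. Let $S$ be a finite set of places containing all places that are not unramified, and such that $\sco_S$ is principal. Let $\Sigma$ be a finite set of places disjoint from $S$ and containing a place $v_0$ where $G$ splits.

Let $\scz$ be the tensor product of the algebra of multipliers with the semigroup algebra of $\prod_{v\in\Sigma}\mathcal C_v$. We view its elements as functions of pairs $(\ell,\al)$, where $\al=(\al_v)_{v\in\Sigma}$. Fix a test function $f_S$. For $z=\beta\otimes\lam$ put
\[
f_z=(f_S)_\beta\otimes\bigotimes_{v\in\Sigma}\theta_{\lam_v}\otimes\bigotimes_{v\notin S\cup\Sigma}e_{K_v},
\]
and extend linearly in $z$. Every rational element in the support of $f_z$ is regular, because it is regular at $v_0$.

\subsection{Elliptic terms}

Let $J(f)=\sum_\delta\vol(L^1(F)\backslash L^1(\ba))\,O(\delta,f)$, summed over the elliptic regular classes of $G(F)$. We use the same notation for linear groups. Let $J^H_{\rm st}(f^H)=\sum_\gamma\prod_vf_v^H(\gamma)$, summed over the elliptic triples $(L,\ve,\gamma)$ belonging to $H$.

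\begin{Prop}\label{prop:ell}
Let $f=f_z$. If $E$ is a field, then $J(f)=o\sum_HJ^H_{\rm st}(f^H)$, where $o=2$ in type (D) and $o=1$ otherwise. The sum is over the finitely many $H$ that are unramified outside $S$. If $G=\GL_m$, then $J(f)=r^{-1}J(f^H)$ with $H=\GL_m$.
\end{Prop}

\begin{proof}
Let $E$ be a field and fix an elliptic polynomial $P$. Then $L$ is a product of $t$ fields, all non-split, and $L^1$ has Tamagawa number $2^t$. If $\delta$ has no root, then it fails to be good at some place, and $P$ contributes to neither side. Otherwise $\delta$ has $2^t$ roots. By Lemma \ref{lem:roots} and class field theory, their characters form a coset of the dual of $\ba_{L_0}^\times/L_0^\times N(\ba_L^\times)$.

Expand $\prod_vf^H_v(\gamma)$ as a sum over adelic classes of $c_\xi$, and sum over the roots. Only rational classes survive, each with weight $2^t$. For rational $c_\xi$ the products of the factors $\Delta$ and $\sfw$ are $1$. The lift of $\delta$ is then the rational one, by Lemma \ref{lem:s}(3). By the Hasse principle, the space defined by $c_\xi$ is isometric to $V$. We thus obtain the contribution of $P$ to $J(f)$, except that in type (D) each class of the full orthogonal group consists of two classes of $G(F)$. The groups $H$ ramified outside $S$ drop out by Theorem \ref{thm:FL} and Lemma \ref{lem:theta}.

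For $\GL_m$ there is one class for each $P$. If it is good, it has $r$ roots with $\ve=1$, and each gives the same adelic orbital integral.
\end{proof}

In type (U) we may also start from a collection $(V_v)_{v\in S}$ which, completed by the unramified spaces outside $S$, comes from no global space. The proof then shows that the right side is zero. We interpret all terms on $\oG$ as zero in this case.

We next use the stabilization of the elliptic regular terms for linear groups \cite{Ko86}, together with the linear transfer theorem and fundamental lemma. It expresses $J(f^H)$ as a non-zero multiple of $J^H_{\rm st}(f^H)$ plus stable terms of smaller products of classical groups. By induction on the dimension, $J^H_{\rm st}$ is a combination of the distributions $J$ of such products. The linear transfer commutes with multipliers. On Iwahori operators it has the form given in Lemma \ref{lem:theta}, by descent to the minimal Levi subgroup. We obtain
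\begin{equation}\label{eq:geom}
J(f_z)=\sum_ja_j\sum_wJ(f_{j,w(z)}),\qquad z\in\scz .
\end{equation}
The terms of this identity are as follows.
\begin{itemize}
\item The index $j$ runs over finitely many products $H_j$ of quasi-split classical groups unramified outside $S$. Each has a test function $f_{j,S}$. The groups, the functions and the constants $a_j$ do not depend on $\Sigma$.
\item The index $w$ runs over a finite, possibly empty, set of homomorphisms from $\scz$ to the corresponding algebra for $H_j$. Each is dual to a map $(\ell',\al')\mapsto(\ell,\al)$. This map is an affine bijection on infinitesimal characters, with real linear part. On exponents it is a unitary twist followed by a shuffle.
\item If $\al_v$ is leading, so is $\al'_v$. Moreover, $\Sat(\al_v)$ is the direct sum of the Satake parameters of $\al_v'$ on the factors of $H_j$, twisted by Hecke characters that depend only on $j$.
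\end{itemize}

\subsection{Isolating the cuspidal terms}

A \emph{level} consists of an open compact subgroup at each finite place of $S$ and a finite set of $K$-types at infinity. Fix a level for each of $f_S$ and the $f_{j,S}$.

A \emph{datum} on one of our groups is a cuspidal representation of a Levi subgroup, not necessarily unitary. We require the induced representation to have non-zero vectors of the given level that are Iwahori-fixed at $\Sigma$ and spherical elsewhere. A datum is \emph{proper} if the Levi subgroup is proper. It \emph{passes through} $(\ell,\al)$ if the induced representation has infinitesimal character $\ell$ and exponents $\al_v$. On $H_j$ this is meant after applying one of the maps above.

\begin{Thm}\label{thm:global}
Suppose that no proper datum on $\oG$ or on any $H_j$ passes through $(\ell,\al)$. Then
\[
\sum_\pi m_{\rm cusp}(\pi)\,m_\al(\pi_\Sigma)\tr\pi_S(f_S)
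=\sum_{j,w}a_j\sum_\sigma m_{\rm cusp}(\sigma)\,m_{\al'}(\sigma_\Sigma)\tr\sigma_S(f_{j,S}).
\]
Here $\al'$ corresponds to $\al$ under $w$. The sums are over cuspidal representations that are spherical outside $S\cup\Sigma$ and whose infinitesimal character corresponds to $\ell$.
\end{Thm}

\begin{proof}
Choose $\lam_0\in\mathcal C_{v_0}$ such that no non-empty signed sum of its entries vanishes. For $\GL_m$, require instead that no proper subset of the entries has the same average as the whole set. Choose a smooth multiplier $\beta$ with small support and $\hat\beta(\ell)\neq0$. Put $u=\hat\beta(\ell)\al_{v_0}^{\lam_0}$. We apply \eqref{eq:geom} to $z_k=z\cdot(\beta\otimes\lam_0)^k$ and let $k\to\infty$, where $z$ will be chosen below. We treat all terms in the same way and write $f_k$ for the test function of any one of them. Exponential rates in the estimates will not depend on $z$.

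\emph{Step 1: the support is elliptic.} A non-elliptic regular rational element stabilizes an isotropic subspace. Let $y\in E^\times$ be its determinant on that subspace. The places above $v_0$ contribute at least $c_0k-O(1)$ in absolute value to $\sum_v\log|y|_v$, where $c_0>0$, by the choice of $\lam_0$. The other places contribute at most $c_0k/2+O(1)$ if the support of $\beta$ is small enough. This contradicts the product formula. For $\GL_m$, argue in the same way after normalizing by the determinant on the whole space.

Thus for large $k$ the kernel $K_k$ of $f_k$ on the automorphic $L^2$-space satisfies $\int K_k(x,x)\,dx=J(f_k)$. The support of $f_k$ has height at most exponential in $k$. If $x$ lies in a Siegel set and $\|x\|$ exceeds a fixed power of this height, then any rational $\delta$ with $f_k(x^{-1}\delta x)\neq0$ lies in a proper parabolic subgroup. Hence $K_k(x,x)$ is supported in $\Omega_k=\{\|x\|\leq e^{A_1k}\}$ for some $A_1$.

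\emph{Step 2: most of the spectrum is negligible.} Decompose the $L^2$-space as $\bigoplus L^2_{\mathfrak X}$ by classes of cuspidal data \cite{MW}. Each $L^2_{\mathfrak X}$ is a direct integral of unitary subquotients of representations induced from data in $\mathfrak X$. At the given level the infinitesimal characters have bounded real part, and only finitely many $\mathfrak X$ have an infinitesimal character in any bounded set. So, given $\vartheta>0$, the multiplier has absolute value at most $\vartheta$ on all but finitely many $L^2_{\mathfrak X}$.

Let $K_k'$ be the kernel on the sum of these spaces. By the Sobolev inequality, vectors of our level satisfy $|\varphi(x)|\ll\|x\|^{B}\|\mathcal D\varphi\|_2$, for a fixed $B$ and a fixed power $\mathcal D$ of a positive elliptic operator. On the spaces in question, $\mathcal Df_k\mathcal D$ has operator norm $O(\vartheta^ke^{A_2k})$, where $e^{A_2}$ bounds the $L^1$-norm of the Iwahori operator attached to $\lam_0$. Therefore
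\[
\int_{\Omega_k}|K'_k(x,x)|\,dx\ll\vartheta^ke^{(A_2+2BA_1)k}.
\]
Choose $\vartheta$ so that this is $o(|u|^k)$.

\emph{Step 3: the choice of $z$.} Finitely many classes $\mathfrak X$ remain. As a datum in such a class is twisted by $s\in\mathfrak a_{M,\bc}^*$, its infinitesimal character and exponents trace out finitely many families $(\ell(s),\al(s))$. A family is a point when $M$ is the whole group.

Consider a family that does not pass through $(\ell,\al)$. Inside $\mathfrak h_\bc^*\times\prod_v(\bc^\times)^{k_v}$, it is cut out by affine equations in the first variable, together with equations expressing each exponent as a constant times the exponential of a real linear form. Polynomials and such exponentials are Fourier transforms of compactly supported distributions. A generic linear combination of the equations is non-zero at $(y\ell,\al)$ for every $y$ in the Weyl group. Take the product of its Weyl translates in the first variable, and multiply by a monomial deep in $\prod\mathcal C_v$. The result lies in $\scz$, vanishes on the family, and is non-zero at $(\ell,\al)$.

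Let $z$ be a high power of the product of these elements over all such families, normalized by $z(\ell,\al)=1$. The spaces of Iwahori-fixed vectors at $\Sigma$ have bounded dimension. So $z$ acts as zero on every generalized eigenspace on which its eigenvalue is zero. By hypothesis, this removes all the remaining classes except for finitely many cuspidal representations passing through $(\ell,\al)$.

\emph{Step 4: conclusion.} Cusp forms decay rapidly, so the kernel of these representations contributes $o(|u|^k)$ outside $\Omega_k$. Hence each term of \eqref{eq:geom} equals $u^k$ times the corresponding sum in the theorem, plus $o(|u|^k)$. Divide by $u^k$ and let $k\to\infty$.
\end{proof}

\section{The functorial lift}\label{sec:lift}

The level of a datum at $\Sigma$ is only Iwahori, so the number of data grows with $\Sigma$. The use of leading exponents overcomes this.

\begin{Lem}\label{lem:finite}
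Fix $H_j$, a level and an infinitesimal character. As $\Sigma$ varies, the data on $H_j$ with leading exponents at all $v\in\Sigma$ have only finitely many families of Satake parameters outside $S$.
\end{Lem}

\begin{proof}
By the geometric lemma, the cuspidal representation of the Levi subgroup itself has leading exponents. By Lemma \ref{lem:leading}, it is spherical for a hyperspecial subgroup at every $v\notin S$. For a general linear factor all such subgroups are conjugate.

For a classical factor with form $h'$, such a subgroup is the stabilizer of a lattice that is self-dual for $\varpi_v^{e_v}h'$, where $e_v\in\{0,1\}$. Choose $y\in F^\times$ with valuation $e_v$ at every $v\notin S$. The form $yh'$ has self-dual lattices outside $S$, so it lies in one of finitely many isometry classes. Its level at $v\in S$ is determined up to conjugacy by the square class of $y$ in $F_v$. We thus have a cuspidal representation of one of finitely many groups, with one of finitely many levels and a given infinitesimal character. Harish-Chandra's finiteness theorem completes the proof.
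\end{proof}

\begin{Prop}\label{prop:lift}
Fix $S$, a level and an infinitesimal character $\ell$ for $\oG$. There is a finite set $\mathcal F$ of isobaric representations of $\GL_N(\ba_E)$ with the following property. If $\Sigma$ is arbitrary and a datum on $\oG$ passes through $(\ell,\al)$ with all $\al_v$ leading, then some $\Pi\in\mathcal F$ has Satake parameter $\Sat(\al_v)$ for every $v\in\Sigma$.
\end{Prop}

\begin{proof}
We argue by induction on the dimension of $\mathrm{Res}_{F/\mathbb Q}G$, including the groups $\GL_m$. By Lemma \ref{lem:leading} we may enlarge $\Sigma$, so we assume that it contains a split place.

Consider first a proper datum, on $\prod\GL_{m_i}(E)\times G'$. It is a tensor product. Its factors have leading exponents, and their levels and infinitesimal characters lie in finite sets. After removing a power of $|\det|$ from the general linear factors, which is determined by the infinitesimal character, we can apply the induction hypothesis. It gives representations $\Pi_i$ and $\Pi'$ from finite sets. We then take
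\begin{equation}\label{eq:proper}
\Pi'\boxplus\mathop{\boxplus}_i(\Pi_i\boxplus\Pi_i^*),
\end{equation}
where $*$ denotes the conjugate dual. If $G'$ is trivial, then $\Pi'$ is absent or is the trivial character, according to the parity of $N$. For $G=\GL_m$ we take $\boxplus_i\Pi_i$. Put all these representations in $\mathcal F$.

By \cite{Art13,Mok}, the Satake parameters of a cuspidal representation of a quasi-split classical group are those of an isobaric representation of a general linear group. So each family in Lemma \ref{lem:finite} gives an isobaric representation of $\GL_N(\ba_E)$, after the twists described below \eqref{eq:geom}. Add these to $\mathcal F$. The levels on the $H_j$ are those of the functions $f_{j,S}$ obtained from the following $f_S$. At the finite places take the idempotent of the level. At infinity take $g*g^*$, chosen to act non-trivially on each of the finitely many representations with the given $K$-types and infinitesimal character.

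Now suppose that a datum on $\oG$ passes through $(\ell,\al)$. We are done if a proper datum on $\oG$, or any datum on some $H_j$, passes through this point. Otherwise Theorem \ref{thm:global} applies and its right side is zero. Its left side is a sum of non-negative terms, and the given datum supplies a positive one. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $S$ such that $\pi$ is spherical outside $S$, and choose a leading exponent of $\pi_v$ for each $v\notin S$. For every finite $\Sigma$, some member of $\mathcal F$ has the Satake parameters of $\pi$ on $\Sigma$. Since $\mathcal F$ is finite, one member has them at all $v\notin S$.
\end{proof}

The same argument gives a lift for every datum that is spherical outside $S$. For a proper datum, with $E$ a field, the lift has the form \eqref{eq:proper}.

\section{Unitary groups}\label{sec:unitary}

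In this section $G$ is of type (U) and $E$ is a field. Let $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_t$ be as in Theorem \ref{thm:B}. For a subset $I$ put $\Pi^-=\boxplus_{i\in I}\Pi_i$ and $\Pi^+=\boxplus_{i\notin I}\Pi_i$, of ranks $b$ and $a$. The representations $\Pi^\pm\otimes(\nu^\pm)^{-1}$ have signs $(-1)^{a-1}$ and $(-1)^{b-1}$. They therefore form a parameter of $H=\U_a\times\U_b$ under standard base change. Let $S\Theta_{v,I}$ be its stable character at $v$, and define
\[
X_{\Pi_v,I}(f)=S\Theta_{v,I}(f^H).
\]
We define $X_{\phi,I}$ in the same way for a local sum $\phi=\bigoplus\phi_i$ of irreducible representations of sign $\varsigma$, possibly with repetitions.

\subsection{Proof of Theorem \ref{thm:B}}

Fix $f_S$ and $\ell$. Let $\Sigma$ consist of split places, and let $\al_v$ be an ordering of the Satake parameter of $\Pi_v$. By the Jacquet-Shalika bound, no ratio $\al_{v,i}/\al_{v,i'}$ equals $q_v$. So the genuine principal series $I(\al_v)$ is irreducible \cite{KLZ}, as are the corresponding principal series of the $H_j$.

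Every datum through $(\ell,\al)$ is therefore spherical outside $S$. These data belong to a finite set independent of $\Sigma$. An isobaric representation over $E$ is determined by its components at almost all places of degree one over $F$ \cite{Ram}. Hence, for large $\Sigma$, every datum through $(\ell,\al)$ has lift $\Pi$. Since $\Pi$ is not of the form \eqref{eq:proper}, none of them is proper. So Theorem \ref{thm:global} applies.

Both $m_\al(\pi_\Sigma)$ and $\sum_wm_{\al'}(\sigma_\Sigma)$ equal the order of the stabilizer of $\al$ in $\prod_{v\in\Sigma}S_m$. We cancel this factor. What remains on the right is a combination of the discrete parts of the trace formulas of the $H_j$, restricted to parameters with lift $\Pi$. The coefficients $a_j$ were produced by the recursion that defines the stable discrete part. Thus the right side is
\[
\sum_I\tau(H)^{-1}S^H_{{\rm disc},I}(f^H),
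\]
provided that $\ell$ corresponds to $\Pi$; otherwise it is zero. Here $\tau(H)$ is the Tamagawa number. The stable multiplicity formula \cite[Theorem 5.1.2]{Mok} gives $S^H_{{\rm disc},I}(f^H)=|\mathcal S_I|^{-1}\prod_{v\in S}S\Theta_{v,I}(f_v^H)$, where $\mathcal S_I$ is the component group of the parameter. If $H$ has $i$ non-trivial factors, then $\tau(H)=2^i$ and $|\mathcal S_I|=2^{t-i}$. Summing over $\ell$ proves the theorem. \qed

By the remark after Proposition \ref{prop:ell}, the formula also holds for a collection $(V_v)$ that is not global, with zero on the left.

\subsection{Orthogonality}

Now let $F$ be $p$-adic. We work on the disjoint union of the covers attached to the two hermitian spaces. We use the following facts about covers \cite{Li12,Li14}. Characters of discrete series are orthonormal for the elliptic inner product. A discrete series $\pi$ has a pseudo-coefficient $f_\pi$, which has trace $1$ on $\pi$ and trace $0$ on the other tempered representations. Its orbital integrals are the conjugate of the character on the elliptic set and zero elsewhere, and $f_\pi(1)>0$. Finally, Casselman's criteria for temperedness and square-integrability hold.

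\begin{Lem}\label{lem:orth}
As $H$ and a discrete parameter of $H$ vary, the transfers of the stable characters restrict to an orthogonal basis of the genuine square-integrable class functions on the elliptic set.
\end{Lem}

\begin{proof}
The map $\gamma\mapsto\gamma^r$ has constant Jacobian. By Weyl's integration formula, the transfer $X$ of a stable character $S\Theta$ is a function supported on good elements. With all characters normalized by $|D|^{1/2}$, it is
\begin{equation}\label{eq:X}
X(\bfs_\xi(\delta))=|r|^{-m}\sum_{(\ve,\gamma)}\Delta(\gamma,\xi)\,S\Theta(\gamma),
\end{equation}
summed over the roots of $\delta$ that belong to $H$.

Suppose that $\delta$ is elliptic and $L$ has $t$ factors. Then there are $2^t$ roots in all, and $2^t$ conjugacy classes in the two groups together. By Lemma \ref{lem:roots}(3), the matrix $2^{-t/2}\Delta$ is unitary. Hence \eqref{eq:X} is, up to a constant, an isometry from the sum of the stable elliptic spaces of the groups $H$ onto the genuine elliptic space. The stable characters of the discrete parameters form an orthogonal basis of the former \cite{Art96,Mok}.
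\end{proof}

\subsection{Positivity}

Let $\phi=\bigoplus_{i=1}^t\phi_i$, with repetitions allowed. Let $\scx_\phi$ be the span of the $X_{\phi,I}$.

\begin{Lem}\label{lem:pos}
The space $\scx_\phi$ is spanned by characters of admissible direct sums of tempered representations. If $\phi$ is discrete, these representations are square-integrable.
\end{Lem}

\begin{proof}
Realize the local data at a place $u$ of a global situation. Take $S$ to contain $u$ and a second non-split place $u'$. At each non-split $v\in S-\{u\}$, choose distinct irreducible representations $\phi_{i,v}$ of $W_{E_v}$, of sign $\varsigma$ and dimension $m_i=\dim\phi_i$. These can be obtained by inducing characters, and the restriction of the central character to a given finite group can be prescribed.

Let $\nu_i$ be a power of $\mu^n$, or of $\mu_0$, that changes the sign $(-1)^{m_i-1}$ to $\varsigma$. We claim that $\U_{m_i}$ has a cuspidal representation $\sigma_i$ with the following properties. It has the chosen parameters, twisted by $\nu_i^{-1}$, at the non-split places of $S$. It is spherical at all other places, including the complex ones.

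To prove the claim, use the simple trace formula \cite[Theorem 7.1]{Art88} with pseudo-coefficients at the non-split places of $S$ and units at the other finite places. At infinity take a bi-$K$-invariant function with values in $[0,1]$, equal to $1$ on $K$, and let its support shrink to $K$. Only finitely many semisimple classes contribute. A non-central class meets $K$ in a set of measure zero, so its contribution tends to zero. The remaining terms are central roots of unity. They all contribute the same positive amount if the central character at $u'$ is chosen suitably. So some cuspidal $\sigma_i$ has non-zero trace. Its parameter is cuspidal, because it is supercuspidal at $u'$. Its local components therefore lie in generic packets, where a pseudo-coefficient detects only its own discrete series \cite{Mok}. This proves the claim.

Let $\Pi_i$ be the base change of $\sigma_i$ twisted by $\nu_i$. For $v\in S-\{u\}$, all $X_{\Pi_v,I}$ are non-zero. At non-split places this follows from Lemma \ref{lem:orth}. At split places $\Pi_v$ is induced from a character $\omega$ that is trivial on $\mu_n^m$. Far from the walls of the split torus, the computation in Lemma \ref{lem:theta} still gives $\Delta=\nu(\gamma)$ up to a constant. So \eqref{eq:X} is a non-zero multiple of $\sum_{y\in S_m}\omega(y\gamma)$ there. Moreover, the $X_{\Pi_{u'},I}$ are linearly independent. Hence so are the products $X'_I=\prod_{v\in S-\{u\}}X_{\Pi_v,I}$.

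Apply Theorem \ref{thm:B} to all collections $(V_v)_{v\in S}$. It gives
\[
\sum_\rho Y_\rho(f_u)\tr\rho(f')=2^{-t}\sum_IX_{\phi,I}(f_u)X'_I(f').
\]
Here $\rho$ runs over irreducible representations at $S-\{u\}$, and $Y_\rho$ is the character of an admissible unitary representation at $u$. At a fixed level the sum is finite, so $f'$ can be chosen to isolate one $\rho$. Thus $Y_\rho$ agrees at every level with an element of the finite-dimensional space $\scx_\phi$, and so lies in it. Conversely, a function $f_u$ killed by all the $Y_\rho$ is killed by $\scx_\phi$, since the $X_I'$ are independent. So the $Y_\rho$ span $\scx_\phi$.

It remains to bound the exponents. Let $M$ be a maximal Levi subgroup, and let $y$ be a contracting element that is central in its cover. By Casselman's theorem, the trace of $y^k$ on the fixed vectors of a small compact open subgroup $C\subset M$ in the normalized Jacquet module is the average of $\delta_P^{-1/2}Y_\rho$ over $y^kC$. Here $Y_\rho$ is unnormalized, and $\delta_P$ is the modulus of the parabolic subgroup. Normalized tempered characters of $H$ are bounded, and those of discrete series tend to zero along such sets. By \eqref{eq:X}, the trace is bounded as $k\to\infty$, and it tends to zero if $\phi$ is discrete. The eigenvalues of $y$ occur with positive multiplicities, so none cancels. Casselman's criteria complete the proof.
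\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

Let $Y$ be one of the characters in Lemma \ref{lem:pos}. A discrete series $\pi$ occurs in $Y$ with multiplicity $Y(f_\pi)=\langle Y,\Theta_\pi\rangle$. By Bessel's inequality, only finitely many occur. For discrete $\phi$, let $\mathcal P_\phi$ be the finite set of representations occurring in $\scx_\phi$. These sets are disjoint, by Lemma \ref{lem:orth} and positivity.

We show that every discrete series $\pi$ lies in some $\mathcal P_\phi$. Take $H=\U_m\times\U_0$. Near the identity $\Delta=1$, so $f_\pi^H$ is the stable orbital integral of $f_\pi\circ\exp$. On an elliptic torus, the term of its germ expansion attached to the zero orbit is a non-zero multiple of $f_\pi(1)$. So $f_\pi^H\neq0$, and therefore $X_{\phi,\emptyset}(f_\pi)\neq0$ for some discrete $\phi$.

Suppose next that $\phi$ is not discrete, and let $Y\in\scx_\phi$ be as above. The stable character of a non-discrete tempered parameter vanishes on the elliptic set. So Lemma \ref{lem:orth} shows that $Y$ is orthogonal to $\scx_{\phi'}$ for every discrete $\phi'$. By positivity and the previous paragraph, $Y$ contains no discrete series.

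Now let $\phi$ be discrete and $\pi\in\mathcal P_\phi$. We have shown that $\Theta_\pi$ is orthogonal to every basis vector of Lemma \ref{lem:orth} other than the $2^t$ vectors $X_{\phi,I}$. Hence $|\mathcal P_\phi|\leq2^t$. On the other hand, the characters in $\mathcal P_\phi$ span a space containing $\scx_\phi$, which has dimension $2^t$. So the two spaces are equal.

For the last assertion, $\pi_v$ occurs in one of the characters $Y_\rho$ obtained from Theorem \ref{thm:B} at the place $v$. As in the proof of Lemma \ref{lem:pos}, $Y_\rho$ lies in $\scx_\phi$. \qed

\section{Descent to the Lie algebra}\label{sec:descent}

It remains to prove Theorems \ref{thm:transfer} and \ref{thm:FL}. In this section $F$ is $p$-adic.

\subsection{Results on Lie algebras}

Let $G_1$ be a connected reductive group, and let $H_1$ be an endoscopic group, not necessarily elliptic. We allow ourselves to change $H_1$ by an isogeny, and to exchange factors of types B and C. We use the following theorems of Waldspurger and Ng\^o, in their standard and non-standard forms \cite{Wa97,Wa06,Wa08,Ngo}.
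\begin{itemize}
\item[(T)] The endoscopic orbital integrals of a test function on $\mathfrak g_1$ are the stable orbital integrals of a test function on $\mathfrak h_1$.
\item[(FL)] If both groups are unramified and $p$ is large, the characteristic functions of hyperspecial lattices correspond.
\end{itemize}
The transfer factor on the Lie algebra transforms under stable conjugacy by a character $\kappa$, and it is constant on a Kostant section \cite{Ko99}. In (FL) it is normalized to equal $1$ at integral elements with regular reduction.

\subsection{Descent of the transfer factor}

Write $\gamma=\gamma_0\exp Y$ with $\gamma_0$ semisimple. We assume either that $Y$ is close to zero, or that the place is unramified and this is the topological Jordan decomposition. Then $\delta=\delta_0\exp X$ with $X=rY$. By Lemma \ref{lem:s}(1), applied with $\omega=\exp(X/2)$, we have $\bfs_\xi(\delta)=\bfs_\xi(\delta_0)\exp X$. The character $\chi$ depends only on $(\ve,\gamma_0)$.

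A \emph{block} is a minimal involution-stable factor $F'$ of $E[\delta_0]$. It is \emph{exceptional} if $E=F$ and $\delta_0=\pm1$ on it. An exceptional block contributes a symplectic or orthogonal factor to the centralizer $G_{\delta_0}$. Any other block is quadratic over its fixed field $F_0'$, and contributes a unitary or general linear factor.

Fix a conjugacy class of $\delta_0$ in $G$ and a lift $\tilde\delta_0$. The corresponding terms of \eqref{eq:transfer} are
\[
\Delta_0(X)\,O(\tilde\delta_0\exp X,f),\qquad\Delta_0(X)=\Delta(\gamma,\xi)\cdot\tilde\delta_0\,\bfs_\xi(\delta_0)^{-1}.
\]
Let $G_1$ be the simply connected cover of the derived group of $G_{\delta_0}$.

\begin{Lem}\label{lem:kappa}
Under stable conjugacy in $G_1$, the function $\Delta_0$ transforms by a character $\kappa$. Up to central tori and the changes allowed above, $H_{\gamma_0}$ is an endoscopic group attached to $\kappa$.
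\end{Lem}

\begin{proof}
We treat the blocks separately. On an exceptional block, $\tilde\delta_0$ commutes with the whole general linear group by (K1). So $\kappa=\chi$. There are two pairs $(\ve,\gamma_0)\in\{\pm1\}^2$ above $\delta_0$. Over one of them $\chi=1$, and over the other $\chi=\eta$. On the remaining factors of $L$, which are split, $\chi$ is trivial.

The elliptic endoscopic group is then the usual one. For a symplectic block it is a symplectic group times an even orthogonal group, with $\eta$ on the latter. For an orthogonal block it is a product of two orthogonal groups, of the same parity as the block. By inspection of the table in Section \ref{sec:transfer}, the corresponding part of $H_{\gamma_0}$ is a Levi subgroup of this group, up to exchanging B and C.

Now take a block that is not exceptional, and let $L$ denote its part of the algebra. For an $F'$-algebra $A$ with involution put $S_A=\ker(N_{A/F'}:A^1\to F'^1)$. Then
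\[
H^1(F_0',S_A)=\{(x,z)\in A_0^\times\times F'^\times:N_{A_0/F_0'}x=z\bar z\}\big/\{(y\bar y,N_{A/F'}y)\}.
\]
A stable conjugate of $X$ is $gXg^{-1}$, where $g$ is $F'$-linear and $g^*g=x\in L_0^\times$. Its invariant in $H^1(F'_0,S_L)$ is $(x,\det g)$. Replacing $\xi$ by $g\xi$ and using (K1), we find
\[
\kappa(x,z)=\chi(x)\,(\delta_0,z)_{F'}^{-1}.
\]

Let $A=F'[\ve,\gamma_0]\subset L$. Then $\kappa$ factors through the norm $S_L\to S_A$. By Tate-Nakayama duality it is given by a Galois-fixed element $s$ of the dual torus of $S_A$. The coordinates of $s$ are indexed by the embeddings of $A_0$ over $F_0'$. Choose $s$ generic in its connected component. It suffices to show that its coordinates are distinct. For then the endoscopic group is the unitary group over $A$, which is this block's part of $H_{\gamma_0}$.

The coincidences among the coordinates define an involution-stable subalgebra $A'\subset A$, and $\kappa$ factors through $S_{A'}$. The character $\kappa(x,z)(\delta_0,z)_{F'}$ does not depend on $z$. So it defines a character of a subgroup of index at most two in $A_0'^\times$. One of its extensions $\chi'$ satisfies $\chi=\chi'\circ N$, and $\chi'(y\bar y)=(\delta_0,y)_{A'}$. By Lemma \ref{lem:roots}, $\chi'$ is the character of a root of $\delta_0$ in $A'$.

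On the non-split factors of $A$ this root equals $(\ve,\gamma_0)$, by Lemma \ref{lem:roots}(3). Since $s$ is generic, $A'$ contains the idempotents of the split factors of $A$. On those factors the two roots differ by $\mu_{2r}\subset F$. Hence $A'$ contains $\ve$ and $\gamma_0$, so $A'=A$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:transfer}}

We claim that for $Y$ near zero, $\Delta_0$ is a constant multiple of the transfer factor of the Lie algebra. The computation of $\kappa$ also applies to the relative position of classes in different pure inner forms of $G_{\delta_0}$. So it suffices to show that $\Delta_0$ is constant on a slice through a regular nilpotent element of the quasi-split form.

Take a block that is not even orthogonal, and let $Q$ be the characteristic polynomial of $X$ over $F'$. The spaces $F'[X]/(Q)$, with $\xi=1$ and $c_\xi$ a constant multiple of $1/Q'(X)$, form such a slice. In the basis $1,X,X^2,\dots$ the involution $\tau_\xi$ does not depend on $Q$, so $\bfs_\xi(\delta_0)$ is constant. The argument of the character in $\Delta$ is a constant of $F'[\ve,\gamma_0]$, up to a square and an element close to $1$. In type (B) we use here that the square class of $P(-1)$ is determined by $\delta_0$. So $\Delta_0$ is constant on the slice.

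On an even orthogonal block, $\bfs_\xi(\delta_0)$ is constant because all the involutions $\tau_\xi$ are conjugate. Up to a constant and a square, $c$ is $c_\xi Q'(X)/X$. Thus $\Delta_0$ is given by Waldspurger's explicit formula for the transfer factor \cite[Chapter X]{Wa01}. This proves the claim.

Harish-Chandra descent holds on covers \cite[\S4]{Li12}, and $\sfw(\gamma)$ is locally constant. So near $\gamma_0$ the function $f^H$ is a finite sum of endoscopic orbital integrals on Lie algebras. By (T), it is a stable orbital integral on the Lie algebra of $H_{\gamma_0}$. It is invariant under the component group of the centralizer, since it depends only on characteristic polynomials. Finally, $f^H$ has bounded support because $\gamma\mapsto\delta$ is proper. The local characterization of stable orbital integrals \cite[Lemma 2.2.A]{LS} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:FL}}

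Both sides vanish unless $\gamma$ is compact, so we use the topological Jordan decomposition. The orbital integrals are weighted counts of self-dual lattices stable under $\delta$. Such a lattice is stable under $\delta_0$ and $X$, and it decomposes by blocks.

Suppose first that $H_{\gamma_0}$ is ramified, as it must be if $H$ is ramified. Then one of its even orthogonal factors has discriminant of odd valuation, and $\gamma$ fixes no self-dual lattice for $H$. On the side of $G$, the corresponding block may have no self-dual lattice. If it has one, then the part on which $\chi=\eta$ has discriminant of odd valuation. In that case, multiplying $c_\xi$ on the block by a non-square unit of $F$ preserves the lattices and changes the sign of $\Delta$. So both sides vanish.

Suppose now that $H_{\gamma_0}$ is unramified. Then $\sfw(\gamma)=1$. The self-dual lattices stable under $\delta_0$ form at most one orbit under $G_{\delta_0}$, and likewise for $H$. So the two sides are the two sides of (FL) for the groups in Lemma \ref{lem:kappa}, up to the normalization of $\Delta_0$.

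It therefore suffices to find one $c_\xi$ with $\Delta=1$ and one self-dual lattice $\Lambda$ with the following properties. It is stable under $\delta$ and $\tau_\xi$, and $X$ has regular reduction on each block. Indeed, we may then take $\tilde\delta_0=\bfk_\Lambda(\delta_0)$, and Lemma \ref{lem:s}(2) gives $\Delta_0=1$ at this point.

Let $P_V$ be the full characteristic polynomial of $\delta$, and put $R=\sco_E[x]/(P_V)$. Identify $V$ with $R\otimes F$ and take $\xi=1$. The ring $R$ is stable under the involution. By Euler's lemma, it is self-dual for $\tr(x\bar y/P_V'(\delta))$.

In type (C), take $c=1$ and $\Lambda=R$. The reduction of $X$ is regular because $R$ is a cyclic module.

In type (U), by \eqref{eq:Pprime} and Hilbert's Theorem 90 for $R$, we can choose $c_\xi$ with $c_\xi P'(\delta)\in R^\times$. Take $\Lambda=R$. Then $\Delta$ is the value of an unramified character at a unit, so it equals $1$.

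In types (D) and (B), take $c=1$. The form on $V$ is then
\[
\tr\Bigl(x\bar y\,\frac{\delta^{m-1}(\delta-\delta^{-1})}{P_V'(\delta)}\Bigr),\qquad\text{respectively}\qquad
\tr\Bigl(x\bar y\,\frac{\delta^{m-1}(\delta+1)}{P(-1)P_V'(\delta)}\Bigr).
\]
In the second formula the fixed line has norm $2/(P(1)P(-1))$, and its complement has determinant $P(1)P(-1)$ modulo squares. So the determinant is $2$ modulo squares, as required.

The even orthogonal blocks have unramified discriminants. Hence $P(-1)$ has even valuation, and in type (D) so does $P(1)$. In type (B) we may therefore rescale the lattice and ignore the factor $P(-1)$. The lattice $R$ is then self-dual except on the even orthogonal blocks. On the block $\delta_0=\pm1$, the quotient $R^\vee/R\cong\sco/P(\pm1)$ is cyclic of even length. Let $\Lambda$ be the lattice halfway between $R$ and $R^\vee$ on each block. By uniqueness it is self-dual and stable under $\delta$ and $\tau_\xi$.

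On an even orthogonal block of dimension $2k$, Euler's lemma shows that $h(X^{2k-2}\xi,\xi)$ is a unit. So the reduction of $X$ has Jordan type $(2k-1,1)$, which is regular. On the other blocks $\Lambda$ is a cyclic module. This completes the proof. \qed

\section{$L$-functions}\label{sec:L}

Let $\pi$ be a genuine cuspidal representation of $\oG(\ba)$. Let $\tau$ be a cuspidal representation of $\GL_k(\ba_E)$, or a genuine cuspidal representation of its standard cover. Define $L^S(s,\pi\times\tau)$ from the tensor product of the Satake parameters.

\begin{Cor}
The function $L^S(s,\pi\times\tau)$ is a finite product of shifted partial Rankin-Selberg $L$-functions of linear groups. In particular, it continues meromorphically to $\bc$ with finitely many poles. After completion by the local factors of the lifts, it satisfies the standard functional equation.
\end{Cor}

\begin{proof}
Apply Theorem \ref{thm:A} to $\pi$. If $\tau$ is genuine, apply to it the case of $\GL_k$, which was proved along with the theorem in Section \ref{sec:lift}.
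\end{proof}

At the end of \cite{Cai}, Cai asks how the $L$-functions for $\oG\times\GL_k$ considered there are related to the $L$-functions for $\oG\times\overline{\GL}_k$ of Gao \cite{Gao} and Kaplan \cite{Kap}. For the covers treated here, the second family is contained in the first. One passes from the second to the first by replacing the genuine representation of $\overline{\GL}_k$ by its lift.

\end{document}
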